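\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Regular or stochastic dynamics]{Regular or stochastic dynamics of multimodal polynomials with bounded cascades}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Palis conjecture, parapuzzle, generalized renormalization, summability}
\subjclass[2020]{Primary: 37E05; Secondaries: 37F31, 37F44}

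\begin{document}
\begin{abstract}
We consider real polynomials of any degree whose critical points are real and have bounded orbits. We prove that almost every such polynomial either is infinitely almost renormalizable, or has each of its critical points attracted to a cycle or summable. The proof rests on a parapuzzle in several complex variables with uniform geometry and bounded distortion of volume.
\end{abstract}
\maketitle

\section{Introduction}
Generalized polynomial-like mappings arise as first return maps to neighborhoods of critical points. They are the main tool for passing from the dynamical plane to the parameter space. With one critical point, hybrid classes are complex hypersurfaces \cite{L1} and the parameter space carries a puzzle \cite{L2}. These facts led to Lyubich's theorem that almost every real quadratic map is regular or stochastic \cite{L3}, and to its extensions \cite{ALM,AM,ALS,Cl}. The corresponding statement for several critical points is the one-dimensional case of the Palis conjecture \cite{Pa}, and it is open.

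Lin, Shen and Wang \cite{LSW} recently proved that hybrid classes with $k$ critical points are locally submanifolds of codimension $k$, with a view to multicritical renormalization. To measure sets of parameters, one also needs control of the $k$ transverse directions, uniformly over all scales. In this paper we obtain such control for maps with bounded central cascades, and we deduce the regular-or-stochastic alternative for almost all of them.

Fix $d\ge2$ and a sign. Let $\mathcal P_d\cong\C^{d-1}$ be the space of polynomials $\pm z^d+a_{d-2}z^{d-2}+\dots+a_0$. Let $\mathcal R_d\subset\R^{d-1}$ consist of the real ones whose critical points are all real and have bounded orbits. A critical point $c$ is {\em summable} if
$$\sum_{n\ge0}|Df^n(f(c))|^{-1}<\infty .$$
An open interval $T$ containing a critical point is {\em $N$-almost restrictive} if there are $p\ge1$ and an open interval $T'\supset T$ such that
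\begin{itemize}
\item $T$ is a component of $f^{-p}(T')\cap\R$;
\item $T,f(T),\dots,f^{p-1}(T)$ are pairwise disjoint;
\item each critical point of $f^p|_T$ stays in $T$ for $N$ iterates of $f^p$.
\end{itemize}
We call $f$ {\em infinitely almost renormalizable} if for every $N$ it has an $N$-almost restrictive interval shorter than $1/N$. This means that $f$ has arbitrarily long central cascades at arbitrarily small scales.

Our main result is the following.

\begin{theorem}\label{thm:main}
For Lebesgue almost every $f\in\mathcal R_d$, one of the following holds:
\begin{enumerate}
\item $f$ has no indifferent cycle, and each critical point is either attracted to an attracting cycle or summable;
\item $f$ is infinitely almost renormalizable.
\end{enumerate}
\end{theorem}

Suppose that all cycles are repelling and all critical points are summable. Then $f$ has an absolutely continuous invariant probability measure \cite{BRSS}. Moreover, almost every such polynomial satisfies the Collet--Eckmann condition, by the Corollary in \cite{GS}. (It is stated there for maps fixing both ends of the interval, which plays no role in its proof.) Hence:

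\begin{corollary}
Almost every $f\in\mathcal R_d$ has an attracting cycle, or is a Collet--Eckmann map with an absolutely continuous invariant probability measure, or is infinitely almost renormalizable.
\end{corollary}

This is not the full Palis conjecture for $\mathcal R_d$. That requires alternative (2) to have measure zero, which we do not prove.

For the families $x^d+a$, Avila, Lyubich and Shen \cite{ALS} proved the sharper statement with ``infinitely renormalizable'' in place of (2); see also \cite{BSS}. Their parapuzzle relies on the conformality of holomorphic maps of one variable. Both \cite{GS} and \cite{Sm} point out that this method does not carry over to several critical points. In that case, the almost-everywhere results known to us either start from summability \cite{GS} or concern infinitely renormalizable maps of bounded type \cite{Sm}. Theorem~\ref{thm:main} assumes neither expansion nor decay of geometry, and the critical orbits may interact in any way. Note that several quadratic critical points can act together like one of high order, and that Fibonacci maps of high order have bounded cascades and wild attractors \cite{BKNS}.

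The proof goes as follows. We slow down the principal nest, so that all critical pieces shrink at comparable rates, and we keep a priori bounds by the Kahn--Lyubich Covering Lemma. At each level, the polynomials conjugate to $f$ outside the critical pieces are parametrized by the solutions of an equation in a product of Teichm\"uller spaces, in the manner of Thurston and Epstein \cite{DH,Ep}. An estimate for quadratic differentials, related to McMullen's uniform twisting \cite{McM}, shows that the solutions form a $k$-dimensional manifold of definite size. The transitions between these manifolds are uniformly non-degenerate and contract exponentially. They need not be close to conformal, but their Jacobians have bounded distortion. Inside each manifold we then find a map whose critical values are all very close to non-returning points. Near that map, a parameter exclusion in the tradition of \cite{Ja,Ts} gives a definite proportion of summable maps. A density argument concludes.

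In \S~\ref{sec:nest} we construct the nests. In \S~\ref{sec:twist} we prove the estimate for quadratic differentials, and in \S~\ref{sec:chart} we use it to build the parapuzzle. In \S~\ref{sec:move} we move the critical values. The parameter exclusion is in \S~\ref{sec:excl}, and Theorem~\ref{thm:main} is proved in \S~\ref{sec:proof}.

\section{Nests and a priori bounds}\label{sec:nest}
The goal of this section is Proposition~\ref{prop:extend}, which continues a nest by bounded steps without loss of moduli.

Let $f\in\mathcal P_d$ be real, with real simple critical points. Let $\cC$ be a set of $k\ge1$ of them, and put $v_c=f(c)$. We fix integers $N$ and $b\ge k(N+2)$; all constants may depend on $d$, $N$ and $b$. We use freely the Koebe distortion theorem and its version for proper maps of bounded degree between disks. Recall that such a map of degree $D$ divides moduli by at most $D$ under pull-back.

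\subsection{Nests}
\begin{definition}
A {\em nest} of length $n$ is a sequence $V_0\supset V_1\supset\dots\supset V_n$, where $V_j$ is a disjoint union of real-symmetric Jordan disks $V_j^c\ni c$, $c\in\cC$. Writing
$$K_j=\{z: f^l(z)\notin V_j\text{ for all }l\ge0\},$$
we require that
\begin{itemize}
\item $f$ maps $V_j^c$ properly, with degree two, onto a Jordan disk $W_j^c$;
\item $\partial W_0^c\subset K_0$ and $\partial W_{j+1}^c\subset K_j$;
\item the critical points outside $\cC$ are attracted to attracting cycles, and the closures of their orbits avoid $\overline{V_0}$.
\end{itemize}
\end{definition}

A {\em pull-back} of $V_j$ of order $m\ge0$ is a component of $f^{-m}(V_j)$. A {\em landing domain} of $V_j$ is a component of $\C\setminus K_j$. Since $\partial V_j\subset K_j$, the first entry map sends each landing domain conformally onto a component of $V_j$.

\begin{lemma}\label{lem:deg}
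Let $U$ be a pull-back of $V_j$ of order $m\ge1$, and let $z\in U$.
\begin{enumerate}
\item If $U$ meets $V_{j+1}$, then $U\subset V_{j+1}$.
\item If $z\in V_{j+s}$ and $z$ visits $V_{j+s}$ at least $s$ times in $[0,m)$, then $U\subset V_{j+s}$.
\item If $z$ visits $V_{j+s}$ at most $r$ times in $[0,m)$, then $f^l(U)$ meets $V_{j+s}$ for at most $r+s$ values $l\in[0,m)$, and $\deg (f^m|_U)\le2^{r+s}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) holds because $f(U)$ misses $K_j\supset\partial W^c_{j+1}$. List the times $l<m$ at which $f^l(U)$ meets $V_{j+s}$ in decreasing order. By (1) and induction, at the $i$-th of them $f^l(U)\subset V_{j+\min(i,s)}$. This gives (2) and (3).
\end{proof}

Put
$$m_j=\min_c\Mod(V^c_{j-b}\setminus \overline{V^c_j})\quad(j\ge b),\qquad \ell^c_j=\dist(v_c,\partial W^c_j).$$
All our nests have $n\geq b$ and $m_j>0$. A landing domain $U$ of $V_j$ lies in a pull-back $\widehat U$ of $V_{j-b}$ of the same order, which has degree at most $2^b$. Thus
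\begin{equation}\label{eqn:collar}
\Mod(\widehat U\setminus\overline U)\ge2^{-b}m_j,\qquad \widehat U\cap K_{j-b}=\emptyset,\qquad \diam U\le C\dist(U,K_{j-b}),
\end{equation}
where $C$ depends only on a lower bound for $m_j$.

The step from $j$ to $j+1$ is {\em $\eps$-thick} if $\ell^c_{j+1}\ge\eps\ell^c_j$ for all $c$. The nest is {\em $\delta$-bounded} if $m_j\ge\delta$ for all $j\ge b$ and each $V_0^c$ contains a {\em trap}. By this we mean a hyperbolic disk of radius $\delta$, within hyperbolic distance $1/\delta$ of $c$, which misses $V_b$ and is mapped by $f$ into $K_0$.

Put $N'=k(N+1)$. A {\em cascade} consists of a level $j$ and a cyclic permutation $c\mapsto c'$ of a non-empty subset of $\cC$, with the following property: the iterate giving the first return of $c$ to $V_j$ maps $V^c_{l+1}$ onto $V^{c'}_l$ for all $j\le l<j+N'$. If the cycle has length $e$, composing these iterates gives a proper map $V^c_{j+e}\to V^c_j$. Its critical values lie in $V_{j+N'-e}$, and each further iterate raises them by at most $e$ levels. So {\em a cascade yields the $N$-almost restrictive interval $V^c_{j+e}\cap\R$}.

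Call $f\in\mathcal R_d$ {\em generic} if it has no multiple critical point, no indifferent cycle and no non-trivial relation $f^i(c)=f^j(c')$ between critical points. Since the postcritical set is real, an indifferent cycle has multiplier $\pm1$. So the non-generic maps lie in countably many algebraic hypersurfaces. A generic infinitely renormalizable map is infinitely almost renormalizable.

\begin{lemma}\label{lem:start}
Let $f\in\mathcal R_d$ be generic and not infinitely renormalizable, and let $\cC\neq\emptyset$ be the set of its critical points in $J(f)$. For all large $b$ there is a nest of length $b$ which is $\delta$-bounded for some $\delta>0$, and whose intervals $V_0^c\cap\R$ are shorter than $1/N$.
\end{lemma}
\begin{proof}
Let $\mathcal O_p$ be the set of real repelling points of period at most $p$. For large $p$, the real preimages of $\mathcal O_p$ accumulate at each $v_c$ from both sides. Otherwise, since there are no wandering intervals \cite{MS}, some $v_c$ lands for every $p$ in a periodic interval with no point of $\mathcal O_p$ in its interior. The point $v_c$ is not asymptotically periodic, so the return map of this interval has cycles of all periods $2^i$. Hence the period of the interval tends to infinity with $p$, a contradiction.

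Choose a finite forward invariant set of such preimages, with points very close to each $v_c$ on both sides. The external rays landing on this set and an equipotential define a puzzle. Let $V^c_j$ be the piece of depth $j+1$ containing $c$. This is a nest. The rays in $\partial W_0^c$ land at the two ends of $W_0^c\cap\R$. So $W^c_b\Subset W^c_0$ as soon as this holds for the real traces, which is the case for large $b$. A small disk next to the equipotential part of $\partial V_0^c$ is a trap.
\end{proof}

\subsection{Extending a nest}
For $r>0$, take the union of $D(v_c,r)$ and all landing domains of $V_j$ that meet it, and fill in the closure of this union. Let $W^c(j,r)$ be the component of the interior that contains $v_c$. Its boundary lies in $K_j$. The landing domains are disjoint and, by (\ref{eqn:collar}), have bounded eccentricity for fixed $j$, so their diameters tend to zero. Hence the closure above is locally connected, and $W^c(j,r)$ is a real-symmetric Jordan disk.

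A nest of length $j$ can be extended at $c$ in either of two ways:
\begin{itemize}
\item a {\em central step}: $W^c_{j+1}$ is the landing domain of $V_j$ containing $v_c$, if there is one;
\item a {\em disk step}: $W^c_{j+1}=W^c(j,\ell^c_j/2)$.
\end{itemize}
For each landing domain $U\subset W^c_j$ of $V_j$ we have $\widehat U\subset W^c_{j+1-b}$. So in both cases the hyperbolic diameter of $W^c_{j+1}$ in $W^c_{j+1-b}$ is bounded in terms of $m_j$. That is,
\begin{equation}\label{eqn:phi}
\Mod(V^c_{j+1-b}\setminus\overline{V^c_{j+1}})\ge\phi(m_j)
\end{equation}
for a fixed non-decreasing function $\phi$ with $0<\phi(x)\le\min(x,1)$.

We say that the levels $j_0,\dots,n$, with $j_0\ge b$, form a {\em run} if there is $S\subset\cC$ such that for $j_0\le j<n$,
\begin{itemize}
\item the step from $j$ to $j+1$ is central at each $c\notin S$;
\item $\partial W^c_{j+1}\subset K_{j_0}$ and $\Mod(V^c_j\setminus\overline{V^c_{j+1}})\ge1$ for each $c\in S$.
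\end{itemize}

We shall use the Covering Lemma of Kahn and Lyubich \cite{KL1}. Let $G:(U,B',B)\to(U_*,A',A)$ be a branched covering between nested triples of Jordan disks, of degree $D$ on $U$ and $D'$ on $B'$. If $0<\Mod(U\setminus \overline B)<\epsilon(\eta,D)$ and $\Mod(A'\setminus \overline A)>\eta\Mod(U\setminus \overline B)$, then
\begin{equation}\label{eqn:KL}
\Mod(U_*\setminus \overline A)\le C\eta^{-1}(D')^2\Mod(U\setminus \overline B),
\end{equation}
with $C$ absolute. The next lemma adapts the argument of \cite{KL2} to our nests.

\begin{lemma}\label{lem:KL}
There are $M'$ and $\delta_*\in(0,1)$ with the following property. If $j_0,\dots,n$ is a run without a cascade and $n\ge j_0+M'$, then
$$m_n\ge\min(\delta_*,2\underline m),\qquad\text{where }\ \underline m=\min\{m_j:n-M'\le j<n\}.$$
\end{lemma}
\begin{proof}
We shall choose $M$ large, and then $M'$ much larger. Put $p=n-b$. We have to bound $\Mod(V^c_p\setminus\overline{V^c_n})$ for $c\notin S$.

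Following central steps, we get times $0=t_0<t_1<\cdots$ and critical points $c=c_0,c_1,\dots$ such that $f^{t_i}:V^c_p\to V^{c_i}_{p-i}$ has degree $2^i$. The orbit avoids $V_{p-i-1}$ strictly between $t_i$ and $t_{i+1}$. We stop when $c_i\in S$ or $i=M$. In the same way there are times $0=s_0<s_1<\cdots$ such that $f^{s_r}(V^c_n)$ is a component of $V_{n-r}$. By induction, up to the stopping time, $s_r=t_{i(r)}$ with $i(r)\ge r$.

{\bf Case 1.} $c_i\in S$ for some $i\le M$. Put $X=f^{t_i}(V^c_n)$. If $X$ is a component of some $V_{n-r}$, $r\le i$, then $X\subset V_{p-i+1}^{c_i}$, so $X$ is surrounded in $V^{c_i}_{p-i}$ by an annulus of modulus at least $1$. Otherwise $f(X)$ lies in a landing domain of $V_{p-M}$. The landing domain of $V_{n-M'}$ around it lies in $W^{c_i}_{p-i}$, because $\partial W^{c_i}_{p-i}\subset K_{j_0}$. By (\ref{eqn:collar}), the modulus between these two domains is at least $2^{-b}\underline m\lfloor(M'-M-b)/b\rfloor$. We pull back with degree at most $2^{M+1}$. The assertion follows if $M'$ is large and $\delta_*\le2^{-M}$.

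{\bf Case 2.} No $c_i$ with $i\le M$ lies in $S$. For $j\ge p-i$, the visits of $c$ to $V_j$ during $[t_i,t_M]$ occur only at times $t_l$. If $j+N'\le n$, then no $k+1$ consecutive such visits can all lie in $V_{j+N'}$, since the critical points visited would contain a cascade. So an orbit segment with $r+1$ visits to $V_{j+N'}$, $r\ge k$, has at least $\lambda r+1$ visits to $V_j$, where $\lambda=1+1/(2k)$. Iterating, we see that if $c$ visits $V_j$ at least $k+1$ times during $[t_i,t_{i'}]$, where $p-i\le j\le n$, then
\begin{equation}\label{eqn:growth}
i'-i\ge k\lambda^{\lfloor(j-p+i)/N'\rfloor}.
\end{equation}
Put $x_r=b-r+i(r)$. Applying (\ref{eqn:growth}) to $s_r,\dots,s_{r+k}$ gives
$$x_{r+k}\ge x_r+k\big(\lambda^{\lfloor(x_r-k)/N'\rfloor}-1\big).$$
As $x_0=b\ge N'+k$, the sequence $x_{kr}$ is strictly increasing, and after a bounded number of terms it is at least squared at each step. Since $x_r\le b+M$, the largest $e$ with $s_e\le t_M$ is $O(\log\log M)$. Put $j=p-e$. By (\ref{eqn:growth}) in the same way, $c$ visits $V_j$ only $O(\log\log M)$ times up to $t_M$.

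Let $G=f^{t_M}:V^c_p\to V^{c_M}_{p-M}$. The set $G(V^c_n)$ lies in a landing domain $A$ of $V_j$. Let $A'=\widehat A$, and let $B\subset B'$ be the preimages of $A\subset A'$ containing $c$. By Lemma~\ref{lem:deg}, $\deg(G|_{B'})\le(\log M)^C$. By (\ref{eqn:collar}),
$$\Mod(A'\setminus\overline A)\ge2^{-b}\underline m,\qquad \Mod(V^{c_M}_{p-M}\setminus\overline A)\ge C^{-1}M\underline m .$$
Put $\eta=2^{-b-2}$. If $\Mod(V_p^c\setminus\overline B)<\min(\epsilon(\eta,2^M),2\underline m)$, then (\ref{eqn:KL}) gives $M\le C(\log M)^{2C}$, which is false for large $M$. Since $V^c_n\subset B$, the lemma follows.
\end{proof}

In a run without a cascade, therefore, the numbers $m_j$ stay above a constant depending only on a lower bound for $m_{j_0}$. They reach $\delta_*$ within a number of steps depending only on that bound.

\begin{proposition}\label{prop:extend}
For each $\delta_0>0$ there are $L$, $\delta_1>0$ and $\eps>0$ with the following property. Consider a nest with $m_n\ge\delta_0$, and assume that $f$ has no $N$-almost restrictive interval inside $V_0$. Then the nest can be extended by at least one and at most $L$ steps, all $\eps$-thick, so that all new $m_j$ are at least $\delta_1$ and the last one is at least $\delta_*$.
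\end{proposition}
\begin{proof}
At $c$ we take central steps until the first level $j$ with $\dist(v_c,K_j)<\eps\ell^c_j$. We then take $b$ disk steps. For $l\ge j+b$ we put $W^c_{l+1}=W^c(j+b,\gamma\ell^c_l)$.

Suppose for the moment that the steps of the last kind satisfy $\Mod(V^c_l\setminus\overline{V^c_{l+1}})\ge1$. Then $m_{l+1}\ge\phi(m_l)$ at every step. There are at most $kb$ levels with a disk step, and between them the levels form runs. There is no cascade. By Lemma~\ref{lem:KL} and induction on the number of runs, we reach a new level with $m_l\ge\delta_*$ within $L$ steps, where $L$ depends only on $\delta_0$. Put $\delta_1=\phi^L(\delta_0)$.

By (\ref{eqn:collar}), $\diam W^c_{l+1}\le C(\delta_1)(\gamma\ell^c_l+\eps\ell^c_j)$. So the supposition holds inductively if $\gamma$ is small in terms of $\delta_1$ and $\eps\le2^{-b}\gamma^{L+1}$. All the steps are then $\eps$-thick.
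\end{proof}

\section{Contraction of quadratic differentials}\label{sec:twist}
This section proves the linear estimates behind the parapuzzle. It will be important that they depend on $\delta$ alone, and not on the thickness of the steps.

For a Beltrami coefficient $\mu$ on $V_n$, let $\widehat\mu$ be its {\em spreading}. This is the pull-back of $\mu$ by the first entry map to $V_n$, extended by zero on $K_n$. Thus $f^*\widehat\mu=\widehat\mu$ outside $V_n$. For a coefficient $\nu$ on the disjoint union $\bigsqcup W_n^c$, we regard $f^*\nu$ as a coefficient on $V_n$, and we let $\Lambda\nu$ be the restriction of $\widehat{f^*\nu}$ to $\bigsqcup W_n^c$. The operator $\Lambda$ is the adjoint of a push-forward operator $\Lambda_*$ on integrable quadratic differentials, with $\|\Lambda_*\|\le1$.

\begin{proposition}\label{prop:twist}
For each $\delta>0$ there are $L$, $\theta<1$ and $\kappa>0$ such that every $\delta$-bounded nest has the following properties.
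\begin{enumerate}
\item If $b\le i\le n-L$, if $q$ is holomorphic and integrable on $V_i$, and if $\mu$ is a coefficient on $V_n$, then $|\int_{V_i}\widehat\mu q|\le\theta\|\mu\|_\infty\|q\|$.
\item If $q$ is holomorphic and integrable on $\bigsqcup(W^c_n\setminus\{v_c\})$ and $0\le t\le1$, then $\|q-t\Lambda_*q\|\ge\kappa\|q\|$.
\end{enumerate}
\end{proposition}

Both statements follow from the next lemma.

\begin{lemma}\label{lem:twist}
For each $\delta>0$ there are $L$ and $\eta>0$ with the following property. Consider a $\delta$-bounded nest, a level $b\le i\le n$, an integrable holomorphic $q\ne0$ on $V_i^c$, and a coefficient $\mu$ on $\C$ with $\|\mu\|_\infty\le1$ and $\mu=0$ on $K_n$. Put $M=0$ if $i\le n-L$, and $M=(b+2)(L+2)$ otherwise. Call $z\in V_i^c$ {\em aligned} if
$$\big|(f^l)^*\mu(z)-\overline{q(z)}/|q(z)|\big|\le\eta$$
for every $l\ge1$ such that $z$ visits $V_n$ at most $M$ times in $[0,l)$. Then the set $Y$ of non-aligned points satisfies $\int_Y|q|\ge\eta\|q\|$.
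\end{lemma}
\begin{proof}
Suppose there are counterexamples with $L\to\infty$ and $\eta\to0$. We identify $V_i^c$ with the unit disk. The idea is to follow orbits up the nest until they have been folded too often for $q$, or have reached a trap.

{\bf Step 1.} For $z\in V^c_i$, let $t_0$ be the time of its $b$-th return to $V_i$. For $1\le s\le i-b$, let $t_s$ be the time of its $(b+1)$-th return to $V_{i-s}$ after $t_{s-1}$. We call $[t_{s-1},t_s]$ {\em stage $s$}, where $t_{-1}=0$. Let $U_s\subset\widehat U_s$ be the pull-backs of $V_{i-s}\subset V_{i-s-b}$ of order $t_s$ containing $z$. By Lemma~\ref{lem:deg},
$$\widehat U_0\subset V^c_i,\qquad\widehat U_s\subset U_{s-1}.$$
Moreover, $f^l(\widehat U_s)$ meets $V_{i-s}$ at most $2b+2$ times during stage $s$. So the degree on $\widehat U_s$ is at most $D_0=2^{2b+2}$ times the degree on $U_{s-1}$, and the degree on $\widehat U_0$ is at most $D_0$.

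In the component $f^{t_s}(\widehat U_s)$ of $V_{i-s-b}$, take the hyperbolic disk $\Delta$ of radius $R_1$ about the critical point. We choose $R_1=R_1(\delta)$ so that $\Delta$ contains the unit neighborhood of $f^{t_s}(U_s)$, and also the trap when $s=i-b$. Let $U_s^+\ni z$ be the pull-back of $\Delta$. The hyperbolic diameter of $U_0^+$ in $V^c_i$ is at most some $R=R(\delta)$.

{\bf Step 2.} Averaging over centers with respect to hyperbolic area, we find concentric hyperbolic disks $B_1\subset B_{R+3}$, of radii $1$ and $R+3$, with
$$\int_{B_{R+3}}|q|+\eta^{-1}\int_{Y\cap B_{R+3}}|q|\le C\int_{B_1}|q|.$$
Place their center at $0$ and normalize $\int_{B_1}|q|=1$. Then $q|_{B_{R+3}}$ lies in a compact family of non-zero holomorphic functions. So $q$ has at most $Z=Z(\delta)$ zeros in $B_{R+2}$, and the area of $Y\cap B_{R+2}$ tends to zero.

Put $D_1=\max(D_0,Z+2)$. We stop at the first stage $s$ for which $\deg(f^{t_s}|_{U_s})>D_1$, or $s=i-b$, or $t_s=\infty$. Call $z$ {\em safe} if, during each of its stages $s$ with $n-i+s\ge L$, it avoids $V_{j(s)}$, where $j(s)=\lfloor(n+i-s)/2\rfloor$.

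Fix $s$, and fix one of the at most $b+2$ visits to $V_{i-s}$ in stage $s$. The points making this visit are partitioned into disks. Each disk is mapped at that time onto a component of $V_{i-s}$ or $V_{i-s+1}$, with degree at most $D_0D_1$. Each preimage of $V_{j(s)}$ in the disk is surrounded by an annulus of modulus at least $(n-i+s)/C$. By the area--modulus inequality, these preimages occupy a proportion at most $Ce^{-(n-i+s)/C}$ of its area. Summing over $s$, we see that the unsafe points have area $O(e^{-L/C})$.

Up to its stopping time, a safe point visits $V_n$ at most $(b+2)L$ times, and not at all if $i\le n-L$.

{\bf Step 3.} Let $Y'$ be the set of points of $B_{R+2}$ that are unsafe or not aligned. Choose $z\in B_1\setminus Y'$ at which the Hardy--Littlewood maximal function of $1_{Y'}$ tends to zero. Let $s$ be its last stage. We have $t_s<\infty$, since otherwise $z$ lands in $K_{i-s}\subset K_n$, where $\mu=0$, and is not aligned.

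Put $G=f^{t_s}$ and $U^+=U_s^+$. Since $G$ has bounded degree on $\widehat U_s$, the disk $U^+$ has bounded eccentricity. So $Y'$ has density $o(1)$ in $U^+$.

The points of $U^+$ have the same stages as $z$ before stage $s$, and they visit $V_n$ at most $2b+2$ times during $[t_{s-1},t_s]$. Suppose that $i\le n-L$ and that $f^l(U^+)$ meets a component of $V_n$ at such a time $l$. As $f^l(z)\notin V_{j(s)}$, this component has diameter $o(\diam f^l(U^+))$, and so its preimage has density $o(1)$ in $U^+$. Hence in all cases, on a subset of $U^+$ of density $1-o(1)$,
\begin{equation}\label{eqn:flat}
G^*\mu\ \text{ and }\ (f\circ G)^*\mu\ \text{ are within $\eta$ of }\ \bar q/|q|.
\end{equation}
If $s=i-b$, this is impossible, since $f^*\mu=0$ on the trap.

{\bf Step 4.} Otherwise $\deg(G|_{U_s})>D_1$. Rescale $U^+$ to unit size, normalize $q$ again, and pass to a limit. We obtain a proper map $G:U^+\to\Delta$ between disks, of some degree $D>Z+2$, and a holomorphic $q\ne0$ on $U^+$ with at most $Z$ zeros. By (\ref{eqn:flat}), all local inverses of $G$ give the same line field from $q$. So the meromorphic function $G^*G_*q/q$ is positive almost everywhere, hence constant. Thus $q=G^*q'$, where $q'$ has at most simple poles.

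Every preimage of a pole of $q'$ is critical, so each pole accounts for at least $D/2$ of the $D-1$ critical points of $G$. Hence $q'$ has at most one pole, and $q$ has at least $2(D-1)-D>Z$ zeros. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
We use the inequality $|w-u|^2\le2-2\operatorname{Re}(w\bar u)$, valid for $|w|\le1=|u|$.

(1) Let $\|\mu\|_\infty=1$. We have $(f^l)^*\widehat\mu(z)=\widehat\mu(z)$ until $z$ has visited $V_n$. So Lemma~\ref{lem:twist} gives $\operatorname{Re}\int\widehat\mu q\le(1-\eta^3/2)\|q\|$.

(2) Suppose that $\|q\|=1$ and $\|q-t\Lambda_*q\|<\kappa$. Let $\nu=\bar q/|q|$, with $\nu=0$ where $q=0$. Then $\|q-t^j\Lambda_*^jq\|\le j\kappa$, and so $\operatorname{Re}\int(\Lambda^j\nu)q\ge1-j\kappa$ whenever $j\kappa<1$. Put $\mu=\widehat{f^*\nu}$. If $z\in V_n$ visits $V_n$ exactly $j$ times in $[0,l)$, then $(f^l)^*\mu(z)=f^*(\Lambda^j\nu)(z)$. For $\kappa$ small in terms of $M$ and $\eta$, this contradicts Lemma~\ref{lem:twist}, applied to $f^*q$ on some component of $V_n$.
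\end{proof}

\section{The parapuzzle}\label{sec:chart}
In this section we attach a $k$-dimensional manifold of polynomials to each level of a nest, and we estimate the transitions between levels. For the Teichm\"uller theory used here, see \cite{GL}.

Let $\cT_j=\prod_cT(W^c_j\setminus\{v_c\})$, the Teichm\"uller spaces being taken relative to the boundary. Let $d_j$ be the maximum of the Teichm\"uller distances. Each factor is a copy of one fixed Banach manifold, and so is each $T(W^c_j)$ and each $T(V^c_j)$. Hence Cauchy estimates near the base points are uniform. A class is {\em real} if it has a real-symmetric representative.

Let $\tau=[\nu]\in\cT_j$. Let $\widehat\mu$ be the spreading of $\mu=f^*\nu$ from $V_j$, and let $h(z)=z+o(1)$ be the qc map with coefficient $\widehat\mu$. A qc self-map of $V_j$ that is the identity on the boundary lifts to all landing domains. By the Bers gluing lemma, the lifts together with the identity on $K_j$ form a qc map. It follows that $h|_{K_j}$ depends only on $\tau$; it is a holomorphic motion of $K_j$. It also follows that $\Lambda$ induces a holomorphic map $\cT_j\to\prod T(W^c_j)$. Let $P:\cT_j\to\prod T(W^c_j)$ forget the punctures, and put
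$$\cZ_j=\{\tau\in\cT_j:P\tau=\Lambda\tau\}.$$

For $\tau\in\cZ_j$ there are qc maps $\chi_c$, equal to the identity outside $W_j^c$, with $\chi_c^*\widehat\mu=\nu$ on $W^c_j$. Define $\widetilde f=\chi_c\circ f$ on $V^c_j$ and $\widetilde f=f$ elsewhere. This map is quasiregular and preserves $\widehat\mu$. So
$$g_\tau=h\circ\widetilde f\circ h^{-1}\in\mathcal P_d .$$
The polynomial $g_\tau$ depends holomorphically on $\tau$. It is conjugate to $f$ outside $V_j$, and its critical values are $v_c(\tau)=h\chi_c(v_c)$.

Extending $\nu$ from $W^c_{j+1}$ to $W^c_j$ by $\widehat\mu$ defines a holomorphic, $1$-Lipschitz map
$$\iota:\cT_{j+1}\to\cT_j .$$
It does not change $\widehat\mu$. So $\iota(\cZ_{j+1})\subset\cZ_j$ and $g_{\iota\tau}=g_\tau$.

For real $\tau\in\cZ_n$, the sets $h(V_j)$, $j\le n$, form a nest for $g_\tau$, which we call the {\em transported} nest. Transport preserves central steps and cascades. Right translation by $h\chi_c$ identifies the spaces $\cT_j\supset\cZ_j$ of the two nests. It is isometric, and compatible with $\iota$ and with $\tau\mapsto g_\tau$. Since $h|_{K_j}$ depends only on $\iota^{n-j}\tau$, we have:
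\begin{equation}\label{eqn:transport}
\text{the levels up to $j$ are transported with dilatation }\exp\big(2d_j(0,\iota^{n-j}\tau)\big).
\end{equation}

\begin{proposition}\label{prop:chart}
For each $\delta>0$ there are $\rho>0$, $C$ and $\theta<1$ such that the following hold for every $\delta$-bounded nest and $j\ge b$.
\begin{enumerate}
\item Within distance $\rho$ of the base point, $\cZ_j$ is a $k$-dimensional complex manifold. It is covered there by a real-symmetric, $C$-bi-Lipschitz holomorphic chart, defined on a ball in $\C^k$.
\item On the ball of radius $\rho$, the map $\iota^l:\cT_{j+l}\to\cT_j$ is $C\theta^l$-Lipschitz. So is the map $\Sigma:\prod T(V^c_{j+l})\to\prod T(V^c_j)$ given by $[\mu]\mapsto[\widehat\mu|_{V_j}]$.
\item If the step from $j$ to $j+1$ is $\eps$-thick, then $D\iota:T_0\cZ_{j+1}\to T_0\cZ_j$ is invertible, and its inverse has norm at most $C/\eps$.
\end{enumerate}
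\end{proposition}
\begin{proof}
(1) At the base point, $DP-tD\Lambda$ is the adjoint of $q\mapsto q-t\Lambda_*q$, acting on holomorphic differentials. By Proposition~\ref{prop:twist}(2), it is uniformly surjective for $0\le t\le1$. So the dimension of its kernel does not depend on $t$, and it is $k$ for $t=0$. A $k$-dimensional subspace is the range of a projection of norm at most $k$. The Implicit Function Theorem now applies with uniform constants.

(2) By Proposition~\ref{prop:twist}(1), for $l=L$ both maps have derivative of norm less than $1$ at the base point, uniformly. For $\iota^L$, apply it to $f^*q$, which is holomorphic on $V_j$. Now use Cauchy estimates and iterate.

(3) Take $\dot\tau\in T_0\cZ_{j+1}$ with $\|D\iota\,\dot\tau\|<1$, and a representative of $D\iota\,\dot\tau$ of norm less than $1$. Let $\alpha$ and $\beta_c$ be the corresponding derivatives of $h$ and $\chi_c$. Then $\|\bar\partial\alpha\|_\infty\le1$ and $\|\bar\partial\beta_c\|_\infty\le2$. As $\beta_c$ vanishes outside $W^c_j$, we have $|\beta_c(v_c)|\le C\ell^c_j$. The class $\dot\tau$ is represented by $\bar\partial$ of any qc vector field that equals $\alpha$ on $\partial W^c_{j+1}\subset K_j$ and equals $\dot v_c=\alpha(v_c)+\beta_c(v_c)$ at $v_c$. Add to $\alpha$ a bump of height $\beta_c(v_c)$ supported in $D(v_c,\eps\ell^c_j)$. This gives $\|\dot\tau\|\le C/\eps$. Both tangent spaces have dimension $k$.
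\end{proof}

We write $\operatorname{vol}_j$ for the $k$-dimensional Hausdorff measure of $d_j$ on the real part of $\cZ_j$. It is comparable to Lebesgue measure in the chart.

\begin{corollary}\label{cor:dist}
Consider a $\delta$-bounded nest whose steps from level $b$ on are $\eps$-thick. There are $\rho>0$ and $C$, depending only on $\delta$ and $\eps$, such that $\iota^{n-b}$ is injective on the ball of radius $\rho$ in $\cZ_n$, and the modulus of its Jacobian varies there by a factor of at most $C$.
\end{corollary}
\begin{proof}
In the charts, each $\iota:\cZ_{j+1}\to\cZ_j$ is a bounded holomorphic map whose derivative at $0$ has bounded inverse. So on a ball of definite size it is injective, and the logarithm of its Jacobian is uniformly Lipschitz. The image in $\cZ_j$ of the ball of radius $\rho$ has diameter at most $C\rho\theta^{n-j}$. These diameters are summable.
\end{proof}

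We also need coordinates that measure the position of a critical value. Choose $x,y\in\partial W^c_n$ with $|x-v_c|=|y-x|=\ell^c_n$. For $a\in K_n$, put
$$\lambda_c(\tau)=\big((h(y)-h(x))(h(\bar y)-h(\bar x))\big)^{1/2},\qquad \psi_c^a(\tau)=\frac{v_c(\tau)-h(a)}{\lambda_c(\tau)},$$
with $\lambda_c(0)=\ell^c_n$. If $|a-v_c|\le\ell^c_n$, then $\psi^a_c$ is holomorphic and uniformly bounded on the chart.

\begin{lemma}\label{lem:coord}
For each $\delta>0$ there is $\eps>0$ with the following property. Consider a $\delta$-bounded nest, a set $S\subset\cC$, and points $a_c\in K_n$ with $|a_c-v_c|\le\eps\ell^c_n$ for $c\in S$. Then the maps $(\psi_c^{a_c})_{c\in S}$ and $(\psi_c^{a_c}+\psi_c^{\bar a_c})_{c\in S}$ from $\cZ_n$ to $\C^S$ have surjective derivative at $0$, with a right inverse bounded in terms of $\delta$.
\end{lemma}
\begin{proof}
Prescribe $|w_c|\le1$ for $c\in S$, and let $w_c=0$ otherwise. Take a bump vector field $\beta_c$ in $W^c_n$ with $\beta_c(v_c)=w_c\ell^c_n$ and bounded $\bar\partial\beta_c$. By Proposition~\ref{prop:twist}(2) and the Hahn--Banach theorem, there is $\nu$ with $\|\nu\|_\infty\le C$ such that $\nu-\Lambda\nu$ is infinitesimally equivalent to $\bar\partial\beta_c$ on each $W^c_n\setminus\{v_c\}$. Then $[\nu]\in T_0\cZ_n$ and $\dot v_c=\alpha(v_c)+w_c\ell^c_n$, where $\alpha$ is the derivative of $h$. The field $\alpha$ is qc, hence log-Lipschitz modulo affine fields. So both $\psi_c^{a_c}$ and $\psi_c^{\bar a_c}$ have derivative $w_c+O(\eps\log(1/\eps))$ along $\nu$.
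\end{proof}

\section{Moving the critical values}\label{sec:move}
We now show that a small change of parameter brings all critical values very close to points that do not return. We treat them one at a time.

\begin{definition}
A nest of length $n$ is {\em $(\delta,\eps,S)$-prepared} if it is $\delta$-bounded and $\dist(v_c,K_{n-b})\le\eps\ell^c_n$ for all $c\in S$.
\end{definition}

We shall use the QC-Criterion of Kozlovski, Shen and van Strien \cite{KSS}, in the form given in \cite{KS}. Let $h:\Omega\to\widetilde\Omega$ be a qc map between Jordan disks, conformal almost everywhere outside a disjoint union of topological disks $U$. Suppose that each $U$ and each $h(U)$ contains a round disk whose radius is $\epsilon$ times its diameter. Suppose also that they are surrounded in $\Omega$ and $\widetilde\Omega$ by annuli of modulus at least $\epsilon$. Then $h|_{\partial\Omega}$ extends to a $K(\epsilon)$-qc map $\Omega\to\widetilde\Omega$.

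\begin{proposition}\label{prop:move}
For each $\delta>0$ there is $\delta'>0$, and for all $\rho,\eps'>0$ there is then $\eps>0$, with the following property. Consider a $(\delta,\eps,S)$-prepared nest of length $n$, with $S\ne\cC$. Then there is a real $\tau\in\cZ_n$ with $d_n(0,\tau)\le\rho$ such that the transported nest has a $\delta'$-bounded extension by at most $1/\eps$ steps, all $\eps$-thick, which
\begin{itemize}
\item either contains a cascade,
\item or is $(\delta',\eps',S')$-prepared for some $S'\supsetneq S$.
\end{itemize}
\end{proposition}
\begin{proof}
We may assume that $\rho$ is small in terms of $\delta$. We shall choose a large $L$ depending on $\delta,\rho,\eps'$, and then a small $\eps$.

{\bf Step 1.} For $c\in S$ choose $a_c\in K_{n-b}$ with $|a_c-v_c|\le\eps\ell_n^c$. The functions $\psi_c^{a_c}+\psi_c^{\bar a_c}$ are real on real classes, and there are fewer than $k$ of them. By Lemma~\ref{lem:coord}, they are constant along some real path $\tau(s)$, $0\le s\le1$, in the ball of radius $\rho$ in $\cZ_n$, with $\tau(0)=0$ and $d_n(0,\tau(1))=\rho$. Let $g_s$ and $h_s$ be the corresponding polynomials and qc maps. We may take $h_s$ to be $2$-qc. Then
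\begin{equation}\label{eqn:stay}
|v_c(\tau(s))-h_s(a_c)|\le C\eps^{1/2}|\lambda_c(\tau(s))|,\qquad c\in S.
\end{equation}

{\bf Step 2.} We extend the transported nest of $g_s$ by at most $L$ steps. For $c\in S$, we use at level $n+l$ the disk $h_s(W^c(n,\gamma^l\ell^c_n))$. By (\ref{eqn:collar}), $W^c(n,\gamma^l\ell^c_n)$ has diameter at most $C(\delta)\gamma^l\ell^c_n$ for $l\le L$, provided that $\eps$ is small. Take $\gamma$ small in terms of $\delta$. By (\ref{eqn:stay}) and quasisymmetry, these steps satisfy the conditions of a run, and their thickness is bounded below in terms of $\delta$.

For $c\notin S$ we take central steps. We stop at the first level $j$ at which a cascade appears, or at which some $c\notin S$ satisfies, for $g_s$,
$$\dist(v_c,K_j)\le2^{-b}\eps'\ell^c_j .$$
In the second case we add $b$ more levels, using disk steps outside $S$. By (\ref{eqn:phi}) and Lemma~\ref{lem:KL}, the resulting nests are $\delta'$-bounded, with $\delta'$ depending only on $\delta$.

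If for some $s$ we stop at a level $j\le n+L-b$, the proposition holds with $\tau=\tau(s)$. Indeed, in the second case the new critical point is prepared by the stopping rule, and those in $S$ remain prepared by (\ref{eqn:stay}) when $\eps$ is small.

{\bf Step 3.} Suppose that we never stop by level $m=n+L-b$. Let $\mathcal N_s$ be the nest of $g_s$ of length $m$. The thickness of its new steps is bounded below in terms of $\delta$ and $\eps'$. By Proposition~\ref{prop:chart}(3), the map $\iota^{m-n}$ for $\mathcal N_s$ is locally invertible. So for $s'$ near $s$, the point $\tau(s')$ lifts to level $m$. Transport by this lift takes $\mathcal N_s$ to $\mathcal N_{s'}$, because it preserves central steps and agrees with $h_{s'}h_s^{-1}$ on $h_s(K_n)$.

Composing finitely many such transports, we obtain $\tau^*\in\cZ_m$ for the nest $\mathcal N_0$, with $\iota^{m-n}\tau^*=\tau(1)$. Its qc map $h$ takes $\mathcal N_0$ to $\mathcal N_1$ and is conformal almost everywhere on $K_m$.

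In both nests, $W^c_m$ has bounded hyperbolic diameter in $W^c_{m-b}$, and $\ell^c_m$ is comparable to $\ell^c_{m-b}$. So $W_m^c$ has bounded eccentricity. By (\ref{eqn:collar}), all landing domains of $V_m$ in $V^c_{m-b}$ have bounded eccentricity and are surrounded there by annuli of definite modulus. By the QC-Criterion, the class of $h$ in $\prod T(V^c_{m-b})$ is $[k_0\mu]$, where $\|\mu\|_\infty\le1$ and $k_0<1$ depends only on $\delta$ and $\eps'$.

Consider the holomorphic map $t\mapsto\Sigma[t\mu]\in\prod T(V^c_n)$ on the unit disk. It is bounded in the Bers embedding. By Proposition~\ref{prop:chart}(2), it is $O(\theta^{L})$ on a disk of definite radius. By the three circles theorem, its value at $k_0$ tends to zero as $L\to\infty$. But this value is the lift of $\tau(1)$ by the double coverings $f:V^c_n\to W^c_n$. Lifting by a finite covering preserves the Teichm\"uller distance, so the value is at distance $\rho$ from the base point. This is a contradiction for large $L$.
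\end{proof}

\section{Parameter exclusion}\label{sec:excl}
The goal of this section is a version of Jakobson's theorem whose constants do not depend on the depth of the nest.

\begin{proposition}\label{prop:excl}
For all $\delta,\rho>0$ there are $\eps,\kappa>0$ with the following property. For every $(\delta,\eps,\cC)$-prepared nest of length $n$, the real ball of radius $\rho$ in $\cZ_n$ contains a set $X$ with $\operatorname{vol}_n(X)\ge\kappa$ such that, if $\tau\in X$ and $g_\tau$ has no indifferent cycle, then all critical points in $J(g_\tau)$ are summable.
\end{proposition}
\begin{proof}
We use the chart of Proposition~\ref{prop:chart}, rescaled so that the parameter $t$ ranges over the unit ball of $\C^k$. We write $z(t)$ for the motion of a point $z$, and we measure lengths near $v_c$ in units of $|\lambda_c(t)|$. Take a small power of two $\rho_0$, and put
$$\rho_{m+1}=\rho_m^2,\qquad r_m=\rho_m^{100},\qquad\eps=r_0 .$$
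Consider a holomorphic motion extending that of $K_n$, over a ball of radius $R$. Let $z\ne z'$ be two of its points, at bounded distance from $v_c$. The function $u=(z(t)-z'(t))/\lambda_c(t)$ has no zeros, and it is bounded on smaller balls by the $\lambda$-lemma. So on the ball of radius $R/2$, Harnack's inequality gives
\begin{equation}\label{eqn:harnack}
|\nabla u|\le CR^{-1}|u|\log(C/|u|).
\end{equation}

{\bf Step 1.} We construct nested families of real dyadic cubes of side $r_m$, starting from one cube $Q_0\ni0$. Each cube $Q$ of generation $m$ carries an extension $V_n\supset V'_0\supset\dots\supset V'_m$ of the nest, with corresponding sets $W_m'^c$ and $K'_m$. We require:
\begin{enumerate}
\item[(a)] $K'_m$ moves holomorphically, compatibly with the dynamics, over the complex ball of radius $\rho_m^6$ about the center of $Q$;
\item[(b)] $D(v_c,\rho_m^2/2)\subset W_m'^c\subset D(v_c,C\rho_m^2)$ for $t\in Q$;
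\item[(c)] there are $a^c_m\in K'_m$ such that, on $Q$, the function $u^c_m=(v_c-a^c_m)/\lambda_c$ satisfies $|u^c_m|\le Cr_m$ and $|\nabla u^c_m-w_c|\le\rho_0+\dots+\rho_m$, where $w_c$ is a fixed vector with $C^{-1}\le|w_c|\le C$.
\end{enumerate}
For $m=0$, take $a^c_0\in K_{n-b}$ within $r_0$ of $v_c$, and put $W_0'^c=W^c(n,\rho_0^2)$. Then (b) follows from (\ref{eqn:collar}) and (c) from Lemma~\ref{lem:coord}. Property (a) is proved as in the inductive step. We put $V'_{-1}=V_n$ and $a^c_{-1}=a_0^c$.

By Lemma~\ref{lem:deg}(1), a landing domain $U$ of $V'_m$ lies in a {\em univalent} pull-back $U^\#$ of $V'_{m-1}$ of the same order. The disk $U^\#$ misses $a^c_{m-1}$.

Given $Q$, we work at its center. Define $W_{m+1}'^c$ as in \S~\ref{sec:nest}, from $D(v_c,\rho_{m+1}^2)$ and the landing domains of $V'_m$ that meet it. Since $|v_c-a^c_{m-1}|\le C\rho_m^{50}$, this disk has diameter at most $C\rho^2_{m+1}$.

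On the ball of radius $2\rho_{m+1}^6=2\rho_m^{12}$, Cauchy's estimate gives $|u^c_m|\le C\rho_m^6$. By (\ref{eqn:harnack}), $\partial W_{m+1}'^c$ stays at distance at least $\rho_m^4/2$ from $a^c_m$ there. So $v_c(t)$ stays in $W_{m+1}'^c(t)$. The motion of $K'_m$ therefore lifts, over this ball, along all orbits avoiding $V'_{m+1}$. By the $\lambda$-lemma it extends to the closure of the set of these preimages, which is $K'_{m+1}$. This gives (a) and (b) for every subcube of $Q$ of side $r_{m+1}$.

We keep a subcube if it contains a parameter at which each $v_c$ is within $2r_{m+1}$ of a point $a^c_{m+1}\in K'_{m+1}$. Then $|a^c_{m+1}-a^c_m|\le Cr_m$. By (\ref{eqn:harnack}), $|\nabla u^c_{m+1}-\nabla u^c_m|\le\rho_{m+1}$, and (c) follows.

{\bf Step 2.} We estimate the discarded measure. If $t$ lies in a discarded subcube, then some $v_c(t)$ lies in a landing domain $U(t)$ of $V'_{m+1}$ of diameter at least $2r_{m+1}$. By (\ref{eqn:harnack}), this diameter varies by a factor less than $2$ over $Q$. At the center of $Q$, the domain $U$ meets the real line within $Cr_m$ of $v_c$. Its diameter $\sigma$ lies in $[r_{m+1},C\rho_mr_m]$, because $U^\#$ misses $a^c_m$.

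Let $U\ne U'$ be landing domains, with the order of $U'$ at least that of $U$. Then $U'^\#$ misses $U$, by Lemma~\ref{lem:deg}(1). So landing domains with diameters in $[\sigma,2\sigma]$ are at mutual distance at least $\sigma/(C\rho_m)$. At most $C\rho_mr_m/\sigma$ of them are relevant.

For a relevant $U$ and $z\in\partial U$, the gradient of $(v_c-z)/\lambda_c$ is close to $w_c$ on $Q$, by (c) and (\ref{eqn:harnack}). So the set $\{t\in Q:v_c(t)\in U(t)\}$ has relative measure at most $C\sigma/r_m$. Summing over $U$ and over dyadic $\sigma$, we see that the discarded proportion of $Q$ is at most $C\rho_m\log(1/\rho_m)$. For small $\rho_0$, the set $X$ of parameters never discarded fills at least half of $Q_0$.

{\bf Step 3.} Let $g$ be the polynomial of some $t\in X$, and assume that it has no indifferent cycle. Constants may now depend on $g$, and $m$ is large. The components of $V'_m$ have inner and outer radii comparable to $\rho_m$.

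A landing domain of $V'_{m-1}$ containing $v_c$ has diameter at most $C|v_c-a^c_{m-2}|\le C\rho_m^{25}$. So a pull-back of $V'_{m-1}$ of positive order that contains a critical point lies in $V'_{m+1}$. Hence $V'_{m-1}$ pulls back univalently along any orbit that avoids $V'_{m+1}$.

Let $\Xi_m$ be the supremum of $\sum_{l=0}^s|Dg^l(x)|^{-1}$ over all $x\in J(g)\cap\R$ and all $s$ such that $x$ avoids $V'_{m+1}$ in $[0,s)$. It is finite by Ma\~n\'e's theorem \cite{MS}. Consider the visits of such an orbit to $V'_m$. By Koebe's theorem, the derivative at the first visit is at least $\rho_{m-1}/C$. Between two consecutive visits, the pull-back of $V'_{m-1}$ lies in $V'_m$, so the derivative is at least $\rho_{m-1}/(C\rho_m)\ge2$. Also $|Dg|\ge\rho_{m+1}/C$ at each visit before time $s$. Therefore
$$\Xi_m\le C\rho_{m-1}^{-1}\rho_{m+1}^{-1}\,\Xi_{m-1}\le\rho_m^{-3}\,\Xi_{m-1},$$
and so $\Xi_m\le C\rho_m^{-6}$.

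Let $c\in\cC\cap J(g)$. At the first entry of $v_c$ to $V'_m$, the univalent pull-back of $V'_{m-1}$ misses $a^c_{m-1}$. So the derivative at that time is at least $\rho_{m-1}/(Cr_{m-1})\ge\rho_m^{-49}$. The terms $|Dg^l(v_c)|^{-1}$, from that time until the first entry to $V'_{m+1}$, thus add up to at most $C\rho_m^{43}$. This is summable in $m$. If $v_c$ never enters some $V'_{m+1}$, the whole series is at most $\Xi_m$.
\end{proof}

\section{The measure of the exceptional set}\label{sec:proof}
In this section we prove Theorem~\ref{thm:main}. Let $\mathcal E_N$ be the set of generic $f\in\mathcal R_d$ that have a non-summable critical point in $J(f)$ and have no $N$-almost restrictive interval shorter than $1/N$. This is a Borel set, and we must show that it has measure zero for each $N$. We first show that it misses a definite part of every ball in the parapuzzle.

\begin{lemma}\label{lem:hole}
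For all $\delta,r>0$ there is $\kappa>0$ with the following property. Consider a $\delta$-bounded nest of length $n$. Assume that the intervals $V_0^c\cap\R$ remain shorter than $1/N$ under transport by any real $\tau$ with $d_n(0,\tau)<r$. Then
$$\operatorname{vol}_n\{\tau\in\cZ_n\text{ real}:\ d_n(0,\tau)<r,\ g_\tau\notin\mathcal E_N\}\ge\kappa .$$
\end{lemma}
\begin{proof}
The nest is $(\delta,\eps,\emptyset)$-prepared for every $\eps$. We apply Proposition~\ref{prop:move} at most $k$ times. The successive constants $\delta'$ are determined first. We then choose $\rho$ much smaller than $r$ and than the radii of the corresponding charts. Finally we choose the constants $\eps$ in reverse order, starting from the one in Proposition~\ref{prop:excl}.

We arrive at a nest of length $n+l$, with $l$ bounded, which either contains a cascade or satisfies the hypothesis of Proposition~\ref{prop:excl}. Cascades are preserved by transport. So in both cases the real ball of radius $\rho$ in $\cZ_{n+l}$ contains a set of definite measure whose polynomials are not in $\mathcal E_N$. Its image under $\iota^l$ lies within $(k+1)\rho$ of the original base point. By Proposition~\ref{prop:chart}(3), $\iota^l$ belongs, in the charts, to a compact family of holomorphic maps with non-zero Jacobian at the origin. Hence the image has definite measure.
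\end{proof}

These balls can be very eccentric in the parameter space, so the Lebesgue density theorem does not apply to them directly. We use instead a growth estimate of the kind familiar from the theory of billiards \cite{Ch}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\mathcal E_N$ has positive measure.

{\bf Step 1.} We first fix the dynamics on the attracting basins. Passing to a subset of positive measure, we may assume that its maps lie in a small open set, over which their attracting cycles and attracted critical points continue analytically to one another. Let $\cC$ be the set of the remaining $k\ge1$ critical points.

For each attracting cycle, record its multiplier and the ratios of the K\oe nigs coordinates of the critical orbits that it attracts. This defines a real-symmetric holomorphic map to $\C^{d-1-k}$. It is a submersion, since qc deformations of the marked quotient tori vary these invariants freely \cite{McS}. By Fubini's theorem, some real fiber $\mathcal M$, of dimension $k$, meets $\mathcal E_N$ in a set of positive measure. We write $|\cdot|$ for Lebesgue measure on $\mathcal M$.

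Let $f_0$ be a density point of this set. Choose $b$ and a nest for $f_0$ by Lemma~\ref{lem:start}. The qc maps $h$ are conformal near the attracting cycles and conjugate the attracted critical orbits. So $\tau\mapsto g_\tau$ sends the real part of $\cZ_b$, near $0$, into $\mathcal M$.

This map is an immersion at $0$. Indeed, suppose that $\dot g=0$. Then $\dot v_c=0$, and the derivative $\alpha$ of $h$ satisfies $\alpha\circ f_0=f_0'\alpha$ on $K_b$. As $\alpha$ is bounded, it vanishes at the escaping points of $K_b$. These are dense in $\partial W^c_b$, so $\dot\tau=0$.

Thus $\tau\mapsto g_\tau$ is a local diffeomorphism onto $\mathcal M$. Let $A_0$ be a very small neighborhood of $f_0$ in $\mathcal M$, and let $E\subset\mathcal E_N\cap A_0$ be compact, with $|E|>0$.

{\bf Step 2.} We construct families $\mathcal A_m$ of disjoint open subsets of $A_0$, called cells, each family covering almost all of $E$. A cell $A$ comes with a nest for a map in $\mathcal E_N\cap A$, and $\overline A$ is parametrized by a subset of the real ball of radius $\rho$ in the last space $\cZ_n$ of this nest. We write $d_A$ for the resulting metric. We start with $\mathcal A_0=\{A_0\}$.

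Given $A\in\mathcal A_m$, cut it by a cubical grid of small mesh $\rho'$ in its chart. In each piece $A'$ that meets $E$, choose a point of $E$ and transport the nest to it. Then apply Proposition~\ref{prop:extend} a fixed number $l$ of times, with $\delta_0=\frac12\min(\delta_*,m_b)$, where $m_b$ refers to $f_0$. These pieces, with their nests, form $\mathcal A_{m+1}$.

The constants are chosen as follows. Suppose that each level, after it is created, is only ever transported with total dilatation at most $2$. Then all the nests are $\delta$-bounded, and $\eps$-thick from level $b$ on, for fixed $\delta$ and $\eps$. By Proposition~\ref{prop:chart}(2), we can choose $l$ so that
\begin{equation}\label{eqn:expand}
d_A\le\tfrac14d_{A'}\quad\text{on }\overline{A'} .
\end{equation}
By (\ref{eqn:transport}) and Proposition~\ref{prop:chart}(2), the total dilatation at any level is at most $e^{C\rho}$. We take $\rho$ so small that this is at most $2$, which justifies the supposition by induction, and so that Corollary~\ref{cor:dist} holds on much larger balls. Finally, by Proposition~\ref{prop:chart}(3), we can take $\rho'$ so small that $\overline{A'}$ lifts into the new ball of radius $\rho$.

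By Corollary~\ref{cor:dist}, Lebesgue measure on each cell is a constant multiple of $\operatorname{vol}_n$, up to a uniformly bounded factor.

{\bf Step 3.} For $x\in A\in\mathcal A_m$, let $r_m(x)=d_A(x,\partial A)$, and put $I_m=\int_Er_m^{-1/2}$. Then $I_0<\infty$. By averaging over translations, we can choose the grid $\Gamma_A$ in each cell so that
$$\int_{E\cap A}d_A(x,\Gamma_A)^{-1/2}\,dx\le C|E\cap A| .$$
By (\ref{eqn:expand}), $r_{m+1}(x)\ge4\min(r_m(x),d_A(x,\Gamma_A))$. Hence $I_{m+1}\le\frac12(I_m+C|E|)$, and the sequence $I_m$ is bounded. So there is $r>0$ such that, for every $m$, the set
$$E_m=\{x\in E:\text{the $d_A$-ball of radius $r$ about $x$ lies in its cell }A\in\mathcal A_m\}$$
has measure at least $|E|/2$.

In each cell, choose a maximal disjoint family of balls of radius $r$ centered in $E_m$. The doubled balls cover $E_m$. By Lemma~\ref{lem:hole}, applied to the nests transported to the centers, a definite proportion of each ball lies outside $E$. Therefore
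$$\Big|\bigcup_{A\in\mathcal A_m}A\setminus E\Big|\ge C^{-1}|E|\qquad\text{for all }m .$$
On the other hand, each cell meets the compact set $E$, and the diameters of the cells tend to zero by (\ref{eqn:expand}). So the left side tends to zero. This contradiction completes the proof.
\end{proof}

\end{document}
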